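\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.12in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fw}{\mathfrak w}
\newcommand{\ns}{\mathrm{ns}}
\newcommand{\la}{\lessapprox}

\title[Growth of nonsimple closed geodesics]{Growth of Nonsimple Closed
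Geodesics in Arithmetic Hyperbolic $3$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $M$ be an orientable arithmetic hyperbolic $3$-manifold. We prove that
its nonsimple closed geodesics have exponential growth rate at most $1$,
which is half the growth rate of all closed geodesics. Equality holds if and
only if $M$ contains a totally geodesic surface, and then almost every
nonsimple closed geodesic lies on such a surface. Otherwise the rate is at
most $11/12$. We also prove the bound $1$ for each fixed crossing angle in
every closed orientable hyperbolic $3$-manifold, and the lower bound
$(d-1)/2$ for arithmetic $d$-manifolds of type~I.
\end{abstract}
\maketitle

\section{Introduction}
A closed geodesic is \emph{nonsimple} if it crosses itself. In dimension at
least three such a crossing is a coincidence. Answering a question of A.~Reid,
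X.~H.~Han and B.~Yang \cite{HY} prove that it is exponentially rare in every
finite-volume hyperbolic manifold of such a dimension. We study how often it
actually occurs, and what causes it.

Let $N_M(L)$ be the number of unoriented primitive closed geodesics of length
at most $L$ in a finite-volume hyperbolic $d$-manifold $M$. Then
$N_M(L)\asymp_M e^{(d-1)L}/L$ by the prime geodesic theorem
\cite{Margulis,GW}. Let $N_M^\ns(L)$ count the nonsimple ones, and put
$$
h^\ns(M)=\limsup_{L\to\infty}\frac1L\log N_M^\ns(L).
$$
A \emph{self-intersection} of a primitive closed geodesic
$\gamma\colon\R/\ell\mathbb Z\to M$ is an unordered pair of distinct times with
the same image. Let $I_M(L)$ be the total number of self-intersections of the
geodesics counted by $N_M(L)$. Totally geodesic surfaces are always complete,
immersed and of finite area.

\begin{theorem}\label{thm:main}
Let $M$ be an orientable arithmetic hyperbolic $3$-manifold, closed or cusped.
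For every $\varepsilon>0$,
$$
N_M^\ns(L)\le I_M(L)\ll_{M,\varepsilon}e^{(1+\varepsilon)L}.
$$
If $M$ contains a totally geodesic surface, then
$$
N_M^\ns(L)=e^{(1+o(1))L}=N_M(L)^{1/2+o(1)}.
$$
If it does not, then $h^\ns(M)\le 11/12$.
\end{theorem}

The theorem gives the exact growth rate for all orientable arithmetic
$3$-manifolds of type~I, among them the figure-eight knot complement.
The closest earlier result is the bound $h^\ns(M)\le d-1-\delta_d$ of
Han--Yang. It holds for all finite-volume $M$ with $d\ge3$, with a small
constant $\delta_d>0$ that comes from quantifier elimination.
Q.~Luo--V.~Markovi\'c \cite{LM} independently show that most closed geodesics
in a closed hyperbolic manifold of dimension at least three have an embedded
collar of inverse polynomial width. Among manifolds with no totally geodesic
surface, those of T.~Chinburg and Reid \cite{CR} have no nonsimple closed
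geodesics, whereas those of K.~Jones and Reid \cite{JR} have some.

Thus surfaces do not account for every self-intersection. Our second theorem
says that they account for all but a small set. A self-intersection in
$M=\Gamma\backslash\HH^3$ cuts the geodesic into two loops with a common
basepoint, which represent elements $a,b\in\Gamma$. We call it \emph{regular}
if some reflection $r$ of $\HH^3$ satisfies
$$
\{rar^{-1},rbr^{-1}\}=\{a,b\},
$$
and \emph{sporadic} otherwise. In the regular case, either both loops preserve
a plane or they are mirror images of each other.

\begin{theorem}\label{thm:structure}
Let $M$ be as in Theorem~\ref{thm:main}. Only
$O_{M,\varepsilon}(e^{(11/12+\varepsilon)L})$ of the self-intersections counted
by $I_M(L)$ are sporadic. At every regular self-intersection, the two branches
span the tangent plane of a totally geodesic surface. Consequently, if $M$
contains a totally geodesic surface, the proportion of nonsimple closed
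geodesics of length at most $L$ that lie on no such surface is
$O_{M,\varepsilon}(e^{-(1/12-\varepsilon)L})$.
\end{theorem}

Two parts of this picture extend to other manifolds.

\begin{theorem}\label{thm:other}
\leavevmode
\begin{enumerate}
\item Let $M$ be any closed orientable hyperbolic $3$-manifold. Uniformly in
$\theta$, at most $O_{M,\varepsilon}(e^{(1+\varepsilon)L})$ of the
self-intersections counted by $I_M(L)$ have angle $\theta$.
\item Let $M=\Gamma\backslash\HH^d$ have finite volume, and suppose that a
reflection commensurates $\Gamma$. Then
$N_M^\ns(L)\gg_M e^{(d-1)L/2}/L^2$ for large $L$. This applies to every
arithmetic manifold of type~I.
\end{enumerate}
\end{theorem}

In particular, the constant $\delta_d$ of \cite{HY} cannot exceed $(d-1)/2$.

Here is the idea of the proofs. As in \cite{CR,HY}, we cut the geodesic at a
self-intersection and express the crossing algebraically. The traces $x,y,z$
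of $a,b,ab$ satisfy
$$
xyz-x^2-y^2=c\,(z^2-4),\qquad c=\cos^2(\theta/2)\in\R .
$$
Chinburg--Reid use the reality of the angle to constrain the quaternion algebra
of $M$. We use it as a divisibility condition. Apart from a factor defined over
the real subfield of the trace field, $z^2-4$ must divide $(x^2-y^2)^2$. By the
divisor bound, the pair $(x,y)$ then leaves only $e^{o(L)}$ possibilities for
$z$, outside some explicit families. In an arithmetic manifold, loops of length
$t$ have only $O(e^t)$ traces, so there are $e^{(1+o(1))L}$ pairs $(x,y)$. This
is the source of the exponent $1$.

To save a further power for sporadic self-intersections, we fix $z$ instead.
The same divisibility confines $z$ to a sparse set and $(x,y)$ to a sublattice.
We count the solutions in that sublattice by slicing it into conics. Finally,
we return from traces to geodesics by counting maximal orders.

Section~\ref{sec:prelim} collects counting lemmas, and Section~\ref{sec:traces}
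translates self-intersections into traces. Section~\ref{sec:sporadic} bounds
the sporadic trace triples. Theorems~\ref{thm:main} and~\ref{thm:structure} are
proved in Section~\ref{sec:count}, and Theorem~\ref{thm:other} in
Section~\ref{sec:other}.
\tableofcontents

\section{Preliminaries}\label{sec:prelim}
Put $T=e^L$, with $L$ large. Implied constants may depend on $M$. We write
$A\la A'$ if $A\ll_\varepsilon T^\varepsilon A'$ for every $\varepsilon>0$. An
algebraic number is \emph{moderate} if it has bounded degree and Weil height
$T^{O(1)}$.

\begin{lemma}\label{lem:divisor}
The following bounds are uniform over number fields $K$ of bounded degree.
\begin{enumerate}
\item A nonzero integral ideal of norm $T^{O(1)}$ has $\la1$ divisors. A
fractional ideal has $\la1$ moderate generators.
\item If $A_1,A_2,A_3\in K^*$ are moderate, then $A_1\xi^2-A_2\eta^2=A_3$ has
$\la1$ solutions in moderate integers $\xi,\eta$ of $K$.
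\item If $K=\overline K\subset\CC$ and $A,A'\in K^*$ are moderate with
$A'\notin\R$, then $\im(A\xi^2)=\im A'$ has $\la1$ solutions in moderate
integers $\xi$ of $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim of (i) is the divisor bound. Two moderate generators differ by
a moderate unit. By Northcott's theorem, the number of roots of unity in $K$ is
bounded, and the logarithmic unit lattice is separated by a constant depending
only on the degree. So there are $(\log T)^{O(1)}$ moderate units. For (ii),
clear denominators and apply (i) in $K(\sqrt{A_1A_2})$ to
$$
(A_1\xi-\sqrt{A_1A_2}\,\eta)(A_1\xi+\sqrt{A_1A_2}\,\eta)=A_1A_3 .
$$
Part (iii) is the case $\eta=\bar\xi$.
\end{proof}

Until Section~\ref{sec:other}, $M=\Gamma\backslash\HH^3$ is orientable and
arithmetic. Let $\widetilde\Gamma$ be the preimage of $\Gamma$ in
$\mathrm{SL}_2(\CC)$. By a \emph{trace} we mean the trace of an element of
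$\widetilde\Gamma$. We use the following facts from
\cite[Chapters 3, 8 and 11]{MR}.
\begin{itemize}
\item Traces are algebraic integers, and their squares generate a number field
$k$ with exactly one complex place. If $M$ has a cusp, $k$ is imaginary
quadratic.
\item The squares of the elements of $\widetilde\Gamma$ generate a quaternion
algebra $B$ over $k$, ramified at every real place.
\item Let $\cO\subset B$ be a maximal order. The images in $\mathrm{PGL}_2(\CC)$
of its norm one group $\cO^1$ and of its normalizer in $B^*$ are commensurable
with $\Gamma$.
\end{itemize}
Let $\fo$ be the ring of integers of $k$, let $\Nm$ be the absolute norm on its
ideals and elements, and put $F=k\cap\R$. Since $\Gamma$ has no elliptic
elements, every trace $\xi$ satisfies
\begin{equation}\label{eq:noelliptic}
\xi^2\notin[0,4).
\end{equation}

We have $g=(g^2+1)/\tr g$ for $g\in\widetilde\Gamma$, and
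$\widetilde\Gamma\cap\cO^1$ has finite index in $\widetilde\Gamma$. Hence
$\widetilde\Gamma\subset\bigcup_{\omega\in\Omega}\omega\cO$ for a finite set
$\Omega\subset\CC^*$ with $\omega^2\in k$ for each $\omega\in\Omega$. For a
product $\omega$ of elements of $\Omega$, let $\Lambda_\omega$ be the set of
algebraic integers in $\omega k$. It is $\omega$ times a fractional ideal.
There are finitely many such modules, and $\Lambda,\Lambda'$ will denote any of
them.

Fix a number field $K=\overline K\subset\CC$ containing $k$ and $\Omega$.
Divisibility and congruences refer to its ring of integers. Extend each real
embedding $\sigma$ of $k$ to $K$. As $B$ ramifies at $\sigma$, every trace has
$\sigma(\xi)\in[-2,2]$. We call $\xi\in\Lambda$ \emph{bounded} if
$|\sigma(\xi)|=O(1)$ for all these $\sigma$. If an ideal $\fa\subset\fo$ divides
a nonzero $\xi\in\Lambda$, then
\begin{equation}\label{eq:product}
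|\xi|^2\prod_\sigma|\sigma(\xi)|=\Nm(\xi^2)^{1/2}\ge\Nm\fa .
\end{equation}
This inequality underlies the clustering of arithmetic length spectra
\cite{LS,Marklof}. The use of Pell equations in (iii) below goes back to
T.~Estermann \cite{Est}.

\begin{lemma}\label{lem:packing}
Let $X,Y,\Nm\fa\le T^{O(1)}$ and $J\ge1$.
\begin{enumerate}
\item There are $O(X/\Nm\fa)$ bounded nonzero $\xi\in\Lambda$ with
$|\xi|^2\le X$ and $\fa\mid\xi$.
\item There are $\la1+X/\Nm\fa$ traces with $|\xi|^2\le X$ and
$\fa\mid\xi^2-4$. Any real affine line in $\CC$ contains
$\la1+(X/\Nm\fa)^{1/2}$ of them.
\item There are $\la X^2/V^2$ traces $\xi\ne\pm2$ with $|\xi|^2\le X$ such that
$\xi^2-4$ is divisible by the square of an ideal of norm at least $V$.
\item There are $O(X/J^2)$ real lines through $0\in\CC$ that contain at least
$J$ bounded nonzero $\xi\in\Lambda$ with $|\xi|^2\le X$. There are $O(XY/J^4)$
real lines through $0\in\CC^2$ that contain at least $J$ pairs
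$(\xi,\eta)\in\Lambda\times\Lambda'$ of bounded nonzero elements with
$|\xi|^2\le X$ and $|\eta|^2\le Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:product}, distinct bounded elements of $\Lambda$ that are congruent
modulo $\fa$ are at distance $\gg(\Nm\fa)^{1/2}$. This gives (i). It also gives
(ii), because $\xi^2\equiv4$ has $O(1)$ roots modulo each prime power, and thus
$\la1$ roots modulo $\fa$.

In (iii), write $(\xi^2-4)=\mathfrak b\fs^2$ with $\Nm\mathfrak b\ll X^2/V^2$.
The elements of $k^*$ that generate the square of a fractional ideal form
finitely many classes modulo $k^{*2}$. So $\xi^2-4$ lies in one of
$O(X^2/V^2)$ square classes. In each class that occurs, fix one value
$A=\xi_1^2-4$. Every $\xi$ belonging to this class satisfies
$A\xi^2-\eta^2=4A$ with $\eta\in\fo$, and Lemma~\ref{lem:divisor}(ii) applies.

For (iv), we may assume $J\ge2$ by (i). Two of the $J$ points differ by a
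vector that spans the line. Its coordinates are bounded and nonzero, and we can
choose the two points so that their squared moduli are $O(X/J^2)$ and
$O(Y/J^2)$, respectively. Count these vectors by (i).
\end{proof}

\section{Traces of self-intersections}\label{sec:traces}
Consider a self-intersection $\{0,t\}$ of a primitive closed geodesic of length
$\ell$. The two velocity vectors are neither equal nor opposite, so they form
an angle $\theta\in(0,\pi)$. Let $\widetilde\gamma$ be a lift, put
$p=\widetilde\gamma(0)$, and let $g\in\widetilde\Gamma$ translate
$\widetilde\gamma$ by $\ell$. Choose $a\in\widetilde\Gamma$ with
$ap=\widetilde\gamma(t)$ and put $b=a^{-1}g$. Then $a$ and $b$ move $p$ by $t$
and $\ell-t$. The oriented axes of $g=ab$ and $g'=ba=a^{-1}ga$ cross at $p$ at
angle $\theta$. In particular, the $\Gamma$-conjugacy class of the pair $(a,b)$
determines the geodesic and its self-intersection. Put
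$$
x=\tr a,\quad y=\tr b,\quad z=\tr g,\quad
\Delta=\tr(aba^{-1}b^{-1})-2,\quad u=2y-xz .
$$

\begin{lemma}\label{lem:equation}
Let $c=\cos^2(\theta/2)$ and $Q=xyz-x^2-y^2$. Then
\begin{align}
Q&=c(z^2-4),\qquad \Delta=(1-c)(z^2-4)\ne0,\label{eq:main}\\
u^2&=x^2(z^2-4)-4Q=(x^2-4c)(z^2-4)\ne0,\label{eq:u}\\
(x^2-y^2)^2&=x^2y^2(z^2-4)-2xyzQ+Q^2.\label{eq:resultant}
\end{align}
This lemma does not require arithmeticity.
\end{lemma}

\begin{proof}
Move $p$ to the fixed point of $\mathrm{SU}(2)$. Then
$2g=z+\sqrt{z^2-4}\,n$ and $2g'=z+\sqrt{z^2-4}\,n'$, where $n,n'$ are the
traceless Hermitian involutions representing the two unit tangent vectors. They
satisfy $nn'+n'n=2\cos\theta$. Hence
$$
\Delta=\tr(gg'^{-1})-2=\tfrac12(z^2-4)(1-\cos\theta).
$$
Fricke's identity $\Delta=z^2-4-Q$ now gives \eqref{eq:main}. The other
identities follow by expanding, and $x^2\ne4c$ by \eqref{eq:noelliptic}.
\end{proof}

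If $a\in\omega\cO$ and $b\in\omega'\cO$, then $x\in\Lambda_\omega$,
$y\in\Lambda_{\omega'}$ and $z\in\Lambda_{\omega\omega'}$. Therefore $Q\in\fo$
and $c\in F$. Part (iii) of the next lemma is a form of the standard
description of Fuchsian subgroups \cite[Section~9.5]{MR}.

\begin{lemma}\label{lem:regular}
\leavevmode
\begin{enumerate}
\item A self-intersection is regular if and only if $z^2$ and $xyz$ are real.
\item If $x^2$ and $z^2$ are real, it is regular.
\item If $z^2$ is real, the plane containing the axes of $g$ and $g'$ covers a
totally geodesic surface in $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Conjugation by a reflection replaces traces by their complex conjugates.
The numbers $z^2$ and $xyz$ do not change if we swap $a,b$ or alter their
signs, so they are real in the regular case.

Conversely, suppose they are real. Then $x^2+y^2=xyz-Q$ and $x^2y^2$ are real,
so $x^2,y^2$ are both real or are complex conjugates. Since $xyz$ is real and
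nonzero, $(\bar x,\bar y,\bar z)$ is the trace triple of $(\pm a,\pm b)$ or of
$(\pm b,\pm a)$ for suitable signs. A pair with $\Delta\ne0$ is determined up to
conjugacy by its trace triple. So some orientation-reversing isometry $r$
permutes $\{a,b\}$ by conjugation. Its square centralizes a nonelementary
group, hence is trivial. Moreover, $r$ permutes the oriented axes of $g$ and
$g'$, so it fixes $p$ and the nonzero sum of their unit tangent vectors. Thus
$r$ is a reflection.

(ii) By \eqref{eq:u} and \eqref{eq:noelliptic},
$(u/xz)^2=(1-4c/x^2)(1-4/z^2)>0$. Hence $y/xz$ is real, and so is $xyz$.

(iii) The elements $j=g^2-g^{-2}$ and $j'=g'^2-g'^{-2}$ of $B$ are nonzero
multiples of $n$ and $n'$, so they generate $B$. We have
$j^2=z^2(z^2-4)$, a positive element of $F$. A real embedding of $k$ extending
the inclusion $F\subset\R$ would therefore split $B$. There is no such
embedding, so $[k:F]=2$ and $\bar k=k$.

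The elements $g^2,g'^2$ are pure translations, so they commute with the
reflection $r_0$ in the given plane. The conjugate-linear automorphism of
$\mathrm M_2(\CC)$ induced by $r_0$ thus preserves $B$ and sends $\cO$ to another
order. Hence $r_0$ commensurates $\Gamma$ and acts on the finite cover of $M$
with group $\Gamma\cap r_0\Gamma r_0$. The plane covers a component of the fixed
set. This component is properly embedded and meets the cusp cross-sections in
closed curves, so it has finite area.
\end{proof}

From now on we consider geodesics with $L-1<\ell\le L$. We order $a,b$ so that
$|x|\le|y|$. We choose their signs so that $x=2$ if $x^2=4$, and $y=x$ if
$y^2=x^2$. We have $|x|\le2e^{t/2}$ and $|y|\le2e^{(\ell-t)/2}$, and $|x|\gg1$
by \eqref{eq:product}. At the cost of a factor $\la1$ in every count, we fix
$\omega,\omega'\in\Omega$ and powers of two $X,Y$ with
\begin{equation}\label{eq:sizes}
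|x|^2\asymp X,\quad |y|^2\asymp Y,\quad |z|^2\asymp T,\qquad
1\ll X\le Y,\quad XY\ll T .
\end{equation}
In particular $X\ll T^{1/2}$. A \emph{solution} is a triple $(x,y,z)$ that
arises from such a self-intersection. It is regular or sporadic according to
Lemma~\ref{lem:regular}(i). Its \emph{weight} is $\Nm\ft$, where $\ft\subset\fo$
is the ideal of largest norm such that
\begin{equation}\label{eq:t}
\ft^2\mid x^2-4,\qquad \ft^2\mid y^2-4,\qquad \ft^2\mid z^2-4,\qquad
\ft^4\mid\Delta .
\end{equation}
Since $0<\Nm\Delta\ll T^2$, every weight is $O(T^{1/2})$.

\begin{lemma}\label{lem:multiplicity}
A solution arises from $\la\Nm\ft$ self-intersections.
\end{lemma}

\begin{proof}
Put $a_1=a/\omega$ and $b_1=b/\omega'$, which lie in $\cO$, and
$$
\Delta_1=\det(a_1b_1-b_1a_1)=-\Delta/(\omega\omega')^2\ne0 .
$$
Then $1,a_1,b_1,a_1b_1$ is a basis of $B$ whose multiplication table depends
only on the solution. By the Skolem--Noether theorem, any other pair giving
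this solution is $\beta^{-1}(a,b)\beta$ with $\beta\in B^*$, and then
$a_1,b_1\in\beta\cO\beta^{-1}$. The normalizer of $\cO$ is commensurable with
$\Gamma$, so each order $\beta\cO\beta^{-1}$ accounts for $O(1)$
$\Gamma$-conjugacy classes of pairs. It remains to count the maximal orders
containing $a_1,b_1$, which we do at each finite place $v$.

If $B$ ramifies at $v$, there is one. Otherwise the maximal orders are the
vertices of the Bruhat--Tits tree. Those containing $a_1,b_1$ lie in a
neighborhood of a path \cite{AC}, and we recall the argument to bound its size.
Let $\pi$ be a uniformizer and $q_v$ the size of the residue field. Let $e$ be
maximal such that
$$
a_1\in\fo_v+\pi^ea_2,\qquad b_1\in\fo_v+\pi^eb_2
$$
with $a_2,b_2$ in a common maximal order. Note that $4e\le v(\Delta_1)$.

If $a_1$ preserves a lattice $\mathcal L$, then $a_2$ preserves
$\mathcal L+a_2\mathcal L$, which lies between $\mathcal L$ and
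$\pi^{-e}\mathcal L$. The same holds for $b_1,b_2$. So a vertex containing
$a_1,b_1$ is within distance $e$ of the subtree of vertices containing $a_2$,
and of the subtree for $b_2$. These subtrees meet, so the vertex is within
distance $e$ of their intersection.

The intersection has no vertex of degree three or more, since $a_2,b_2$ would
be scalar modulo $\pi$ there, contrary to the choice of $e$. If it contains a
path of length $l$, then $a_2,b_2$ are simultaneously triangular modulo
$\pi^l$, so $l+4e\le v(\Delta_1)$. The number of vertices containing $a_1,b_1$
is therefore at most $3(1+v(\Delta_1))q_v^{e}$, and is one if $v(\Delta_1)=0$.

Finally, $\pi^{2e}$ divides the discriminants of $a_1$, $b_1$ and $a_1b_1$.
Hence $e\le v(\ft)$ outside a fixed finite set of places, and
$e\le v(\ft)+O(1)$ on that set. Multiply over $v$ and use the divisor bound.
\end{proof}

\section{Sporadic solutions}\label{sec:sporadic}
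In this section we count sporadic solutions without their weights. For a trace
$z$ with $|z|^2\asymp T$, let $\fm$ be the integral ideal of $F$ of largest norm
that divides $z^2-4$. Write
$$
(z^2-4)=\fm\fw,\qquad \fw=\fw_0\fs^2,\qquad \fr=\fw_0\fs,
$$
where $\fw_0\subset\fo$ is squarefree.

For a solution, $Q=c(z^2-4)$ is integral and $c\in F$. So the denominator of
$c$ divides $\fm$, and $\fw\mid Q$. Identities \eqref{eq:resultant} and
\eqref{eq:u} give
\begin{equation}\label{eq:divides}
\fw\mid(x^2-y^2)^2,\qquad \fw\mid u^2 .
\end{equation}
Since $u\in\omega'k$, the valuation of $u^2$ is even outside a fixed finite set
of primes. Thus there is a fixed positive integer $n_0$ such that
\begin{equation}\label{eq:r}
\fr\mid n_0u,\qquad\text{and so}\qquad \Nm\fr\ll|u|^2\ll Y+XT\ll T^{3/2}.
\end{equation}

\begin{lemma}\label{lem:determined}
Each ideal $\fw$ arises from $\la1$ traces $z$ with $|z|^2\asymp T$ and
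$z^2\notin\R$. Each pair $(x,y)$ with $x^2\ne y^2$ belongs to $\la1$ sporadic
solutions.
\end{lemma}

\begin{proof}
Complex conjugation fixes $\fm$. So $\zeta=(z^2-4)/(\bar z^2-4)$ generates the
fractional ideal $\fw\overline\fw^{-1}$ of $K$, and there are $\la1$ choices for
it. If $z^2\notin\R$, then
$$
z^2-\zeta\bar z^2=4(1-\zeta)\ne0,
$$
and Lemma~\ref{lem:divisor}(ii) proves the first claim. By \eqref{eq:divides}
and the divisor bound, this proves the second claim for solutions with
$z^2\notin\R$. A sporadic solution with $z^2\in\R$ has $Q\in\R$, so
\begin{equation}\label{eq:realz}
\im(xyz)=\im(x^2+y^2)\ne0 .
\end{equation}
For any $(x,y)$, this leaves at most one $z$ in each of $\R$ and $i\R$.
\end{proof}

\begin{lemma}\label{lem:few}
The number $n(R)$ of traces $z$ with $|z|^2\asymp T$, $z^2\notin\R$ and
$\Nm\fr\le R$ satisfies
$$
n(R)\la\min\{R,\ R^{1/2}+T^{2/3}\}.
$$
\end{lemma}

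\begin{proof}
There are $O(R)$ ideals $\fr$, and $\fw\mid\fr^2$. So the first bound follows
from Lemma~\ref{lem:determined}.

For the second, fix the sign of each $\sigma(z)$ and fix, up to a factor of
two, the numbers
$$
\rho_\sigma=4-\sigma(z)^2,\qquad P=\Nm(\fm\fo),\qquad S=\Nm\fs^2 .
$$
Put $D=T^2\prod_\sigma\rho_\sigma\asymp\Nm(z^2-4)$. Then $1\ll D\ll T^2$, so
there are $\la1$ cases. Within a case, two traces differ by $O(\rho_\sigma)$ at
$\sigma$. Using \eqref{eq:product} as in Lemma~\ref{lem:packing}(ii), the number
of them with $\fa\mid z^2-4$ is
$$
\la1+T\prod_\sigma\rho_\sigma/\Nm\fa\ll1+D^{1/2}/\Nm\fa .
$$
There are $O(S^{1/2})$ choices of $\fs$ and, since $[k:F]\ge2$, there are
$O(P^{1/2})$ choices of $\fm$. Taking $\fa=\fm\fo$, $\fs^2$ or $\fm\fs^2$, we
find that the number of traces in our case is
\begin{equation}\label{eq:three}
\la A^{1/2}+(D/A)^{1/2}\qquad\text{for each }A\in\{P,S,PS\}.
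\end{equation}
If $PS\le T^{4/3}$, take $A=PS$ and use $D/PS\asymp\Nm\fw_0\le R$. Otherwise
$A=\max\{P,S\}$ exceeds $T^{2/3}$. If $A\le T^{4/3}$, then \eqref{eq:three} is
$\la T^{2/3}$. If $P>T^{4/3}$, then $\Nm\fw\ll T^{2/3}$, and
Lemma~\ref{lem:determined} gives the same bound. If $S>T^{4/3}$, it follows from
Lemma~\ref{lem:packing}(iii).
\end{proof}

We next fix $z$. Slicing a quadric into conics is a familiar way of counting
its integral points; compare D.~R.~Heath-Brown \cite{HB}.

\begin{lemma}\label{lem:fixedz}
Fix $z$ and put $R=\Nm\fr$. With $\la(T/R)^{1/2}$ exceptions, the pairs $(x,y)$
for which $(x,y,z)$ is a solution lie on four real lines through $0\in\CC^2$.
\end{lemma}

\begin{proof}
The pairs $(x,y)\in\Lambda_\omega\times\Lambda_{\omega'}$ with
$\fr\mid n_0(2y-xz)$ form a subgroup $\mathcal L$ of index at most $R$. By
\eqref{eq:r}, it contains our pairs. The identity
$2(xy'-x'y)=x(2y'-x'z)-x'(2y-xz)$ shows that
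\begin{equation}\label{eq:det}
\fr\mid2n_0\det(w,w')\qquad(w,w'\in\mathcal L).
\end{equation}
Apply Minkowski's theorem at the archimedean places of $k$. It gives a nonzero
$(x_0,y_0)\in\mathcal L$ with bounded coordinates such that
$$
|x_0|^2\le\lambda X,\qquad|y_0|^2\le\lambda Y,\qquad
\lambda\asymp(R/XY)^{1/2}.
$$
Put $q_0=x_0^2+y_0^2-x_0y_0z$. If $q_0$ were zero, $\mu=y_0/x_0$ would be an
eigenvalue of $g$, with $\mu^2$ a unit of $k$. A real embedding of $k$ would
force $\mu^2=\pm1$, since $|\sigma(\mu^2+\mu^{-2})|\le2$. If there is none,
every unit is a root of unity. Both contradict $|\mu|\ne1$, so $q_0\ne0$.

The linear forms
$$
\phi=x_0y-y_0x,\qquad \psi=2x_0x+2y_0y-z(x_0y+y_0x)
$$
are therefore coordinates on $\CC^2$. They satisfy
$\psi^2-(z^2-4)\phi^2=-4q_0Q$. For a solution, \eqref{eq:main} gives
\begin{equation}\label{eq:slice}
\im\frac{\psi^2}{q_0(z^2-4)}=\im\frac{\phi^2}{q_0}.
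\end{equation}
Suppose that the right side is nonzero. We have $|\phi|^2\ll\lambda XY$. By
\eqref{eq:det} and Lemma~\ref{lem:packing}(i), the number of values of $\phi$
is $O(\lambda XY/R)=O((T/R)^{1/2})$. Each allows $\la1$ values of $\psi$, by
Lemma~\ref{lem:divisor}(iii).

If both sides of \eqref{eq:slice} vanish, each of $\phi,\psi$ lies on one of two
real lines. So $(x,y)$ lies in one of four real planes, and $|\det|$ defines an
area on each of them. Consider the origin together with the $m$ pairs in one
such plane, and suppose they are not collinear. Every triangle with vertices
among these points has area $O((XY)^{1/2})$, so their convex hull has area
$O(T^{1/2})$. By \eqref{eq:det} and \eqref{eq:product}, every nondegenerate such
triangle has area $\gg R^{1/2}$. A triangulation of the hull using all $m+1$
points has at least $m-1\ge m/2$ triangles. Hence $m\ll(T/R)^{1/2}$.
\end{proof}

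\begin{proposition}\label{prop:sporadic}
There are $\la T^{5/6}$ sporadic solutions.
\end{proposition}

\begin{proof}
\emph{Solutions with $z^2\in\R$.} There are $\la T^{1/2}$ such $z$. By
Lemma~\ref{lem:regular}(ii), $x^2\notin\R$, so \eqref{eq:u} gives
$\im u^2=(z^2-4)\im x^2\ne0$. Thus $(x,z)$ leaves $\la1$ values of $u$, and there
are $\la XT^{1/2}$ solutions.

On the other hand, \eqref{eq:realz} gives $|\im(xyz)|\ll Y$. For fixed $x$, this
confines $y$ to two strips of width $O(Y/(XT)^{1/2})$ and length $O(Y^{1/2})$.
The values of $y$ are uniformly separated, and $(x,y)$ leaves at most two values
of $z$. So the number of solutions is also
$$
\ll XY^{1/2}\bigl(1+Y/(XT)^{1/2}\bigr)\ll T^{3/4}+T/X .
$$
The smaller of the two bounds is $\la T^{3/4}$.

\emph{Solutions with $x=y$.} Here $z\in\fo$, and \eqref{eq:main} becomes
\begin{equation}\label{eq:equal}
x^2=c(z+2).
\end{equation}
For a real line $l$ through $0\in\CC$, let $n_1(l)$ and $n_2(l)$ count the values
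of $x$ and of $z+2$ on $l$. Lemma~\ref{lem:packing}(iv) gives
$\sum n_1(l)^2\la X$ and $\sum n_2(l)^2\la T$. Squaring is two-to-one on lines.
By Cauchy--Schwarz, the number of solutions is at most
$$
\sum_l n_1(l)\,n_2(l^2)\la(XT)^{1/2}\ll T^{3/4}.
$$

\emph{The remaining solutions.} Sort them dyadically by $R\asymp\Nm\fr$. By
Lemma~\ref{lem:few}, the total number of exceptions in Lemma~\ref{lem:fixedz}
is
$$
\la\max_R\ \min\{R,R^{1/2}+T^{2/3}\}\,(T/R)^{1/2}\ll T^{5/6}.
$$
By \eqref{eq:r} and Lemma~\ref{lem:few}, only $\la T^{3/4}$ values of $z$ occur,
each with four lines. Put $J=T^{1/16}$. The lines carrying fewer than $J$ pairs
$(x,y)$ contribute $\la T^{3/4}J$ solutions. By Lemma~\ref{lem:packing}(iv) and
a dyadic sum, the other lines carry $O(T/J^3)$ distinct pairs. Each pair belongs
to $\la1$ sporadic solutions, by Lemma~\ref{lem:determined}. Both contributions
are $\la T^{13/16}$.
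\end{proof}

\section{Counting self-intersections}\label{sec:count}
By Lemma~\ref{lem:multiplicity}, it remains to sum the weights. Parabolic loops
need a separate argument, because \eqref{eq:t} imposes no condition on $x$ when
$x=2$.

\begin{lemma}\label{lem:weightregular}
The regular solutions have total weight $\la T$.
\end{lemma}

\begin{proof}
As we saw in Lemma~\ref{lem:regular}, either $x,y\in\R\cup i\R$ or
$y=\pm\bar x$. This leaves $\la(XY)^{1/2}+X\ll T^{1/2}$ pairs. If
$(x,y)\ne(2,2)$, the pair leaves $\la1$ choices of $\ft$. Since
$z\in\R\cup i\R$, Lemma~\ref{lem:packing}(ii) shows that each choice contributes
weight
\begin{equation}\label{eq:line}
\la\Nm\ft\,\bigl(1+T^{1/2}/\Nm\ft\bigr)\ll T^{1/2}.
\end{equation}
The pair $(2,2)$ has $\la T^{1/2}$ values of $z$, each of weight $O(T^{1/2})$.
\end{proof}

\begin{lemma}\label{lem:weightsporadic}
The sporadic solutions with $x\ne2$ have total weight $\la T^{11/12}$.
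\end{lemma}

\begin{proof}
Put $U=T^{1/12}$. By Proposition~\ref{prop:sporadic}, solutions of weight less
than $U$ contribute $\la T^{5/6}U=T^{11/12}$.

By Lemma~\ref{lem:packing}(ii) and (iii), the number of pairs $(x,\ft)$ with
$\Nm\ft\asymp V$ is $\la\min\{V+X/V,\ X^2/V^2\}$. So there are
$\la X/U+X^{2/3}$ pairs with $\Nm\ft\ge U$. Fix one. It allows
$\la1+Y/(\Nm\ft)^2$ values of $y\ne x$, each with $\la1$ values of $z$. These
have total weight $\la T^{1/2}+Y/U$. If $y=x$, then \eqref{eq:equal} places $z$
on a real affine line, and \eqref{eq:line} applies. The sum over all pairs is
$$
\la(X/U+X^{2/3})(T^{1/2}+Y/U)\ll T/U+T^{5/6}\ll T^{11/12},
$$
by \eqref{eq:sizes}.
\end{proof}

\begin{lemma}\label{lem:weightparabolic}
The sporadic solutions with $x=2$ have total weight $\la T^{5/6}$.
\end{lemma}

\begin{proof}
Now $a$ is parabolic, so $k$ is imaginary quadratic, $F=\mathbb Q$, and $y,z$ lie
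in the same lattice $\Lambda\subset\CC$. Lemma~\ref{lem:regular}(ii) gives
$z^2\notin\R$. Write $y-z=jv$, where $j$ is a positive integer and $v$ is
primitive in $\Lambda$. Since $\Delta=(y-z)^2$, we have
$$
\ft^2\mid jv,\qquad z^2-4=mv^2,\qquad m=j^2/(1-c)\in\mathbb Q .
$$
Let $\fv\subset\fo$ be the ideal of largest norm with $\fv^2\mid v$. Fix dyadic
sizes $|v|^2\asymp W$ and $\Nm\fv\asymp V$, so that $V\ll W^{1/2}$.

For a rational prime $p$, let $\nu_1,\nu_2$ be the extensions of its valuation
$\nu_p$ to $k$, equal if there is only one. Put $e_i=\frac12\nu_i(v^2)$, ordered
so that $e_2\le e_1$. As $v$ is primitive, $e_2=O(1)$. Outside a fixed finite
set of primes, which we take to include the ramified ones, $e_2=0$ and
$e_1\in\mathbb Z$.

In particular, $m$ has bounded denominator, so it takes $O(T/W)$ values. By
Lemma~\ref{lem:divisor}(ii), there are $\la T/W$ pairs $(z,v)$. On the other
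hand, Lemma~\ref{lem:packing}(i) leaves $O(W/V)$ values of $v$, and $v$
determines $\fw$. By Lemma~\ref{lem:determined}, there are also $\la W/V$ pairs
$(z,v)$.

Fix $(z,v)$ and one of the $\la1$ ideals $\ft$ with $\ft^2\mid z^2-4$. Averaging
the inequalities $\nu_p(j)\ge2\nu_i(\ft)-e_i$ gives
$$
\nu_p(j)\ge\nu_p(\Nm\ft)-(e_1+e_2)/2 .
$$
Outside the finite set we have $\nu_p(\Nm\fv)=\lfloor e_1/2\rfloor$. As
$\nu_p(j)$ is an integer, it is at least $\nu_p(\Nm\ft/\Nm\fv)$. On the finite
set the same holds up to $O(1)$. So $j$ is a multiple of an integer
$\gg\Nm\ft/V$ determined by $\ft$ and $v$. Since $0<j\ll(T/W)^{1/2}$, these
values of $j$ have total weight $O(V(T/W)^{1/2})$. Altogether the weight is
$$
\la(T/W)^{1/3}(W/V)^{2/3}\cdot V(T/W)^{1/2}
=T^{5/6}V^{1/3}W^{-1/6}\ll T^{5/6},
$$
as required.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:structure}]
Combine Lemma~\ref{lem:multiplicity} with
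Lemmas~\ref{lem:weightregular}--\ref{lem:weightparabolic}. The geodesics with
length in $(L-1,L]$ have $\la T$ regular self-intersections and $\la T^{11/12}$
sporadic ones. Summing over intervals gives both upper bounds.
Lemma~\ref{lem:regular} provides the surface at a regular self-intersection. If
$M$ has no totally geodesic surface, every self-intersection is thus sporadic,
and $h^\ns(M)\le11/12$.

Suppose that $\Sigma\to M$ is a totally geodesic surface, which we may take to
be orientable. It has $\gg e^L/L$ primitive closed geodesics of length at most
$L$, and only polynomially many are simple \cite{BS,Mirzakhani}. Each nonsimple
one covers a nonsimple closed geodesic of $M$. Every closed geodesic of $M$
meets a fixed compact set, over which the proper immersion $\Sigma\to M$ has
bounded multiplicity. So the correspondence is boundedly many-to-one, and
$N_M^\ns(L)\gg e^L/L$. This gives the remaining assertions.
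\end{proof}

\section{Nonsimple closed geodesics in other hyperbolic manifolds}
\label{sec:other}

\begin{proof}[Proof of Theorem~\ref{thm:other}\textup{(i)}]
Conjugate $\widetilde\Gamma$ into $\mathrm{SL}_2(K)$ for a number field $K$
\cite[Chapter~3]{MR}. Define $(a,b)$ as at the start of
Section~\ref{sec:traces}, with $a$ the shorter loop and with $p$ in a fixed
compact set. Then $a$ moves a fixed basepoint by at most $L/2+O(1)$, so it has
$O(T)$ possible values. Both $a$ and $b$ have word length $O(L)$. Their entries
are therefore moderate, with a common denominator of size $T^{O(1)}$ that
depends only on $L$. After clearing it, we may use Lemma~\ref{lem:divisor}.

Fix $a$ and $\theta$. If some $b$ exists, then $c$ is moderate by
\eqref{eq:main}. Equation \eqref{eq:u} reads
$$
(x^2-4c)z^2-u^2=4(x^2-4c)\ne0,
$$
so there are $\la1$ pairs $(y,z)$. Diagonalize the loxodromic element $a$ by a
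matrix with moderate entries in $K(\sqrt{x^2-4})$. In this basis, $y$ and $z$
determine the diagonal entries of $b$. The other two entries have product
$-\Delta/(x^2-4)\ne0$. Lemma~\ref{lem:divisor}(i) leaves $\la1$ choices for
them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:other}\textup{(ii)}]
Let $r$ be the reflection and $\Pi$ its mirror. It normalizes the lattice
$\Gamma_0=\Gamma\cap r\Gamma r$. Choose $o\in\Pi$ and a geodesic through $o$
that is neither contained in $\Pi$ nor orthogonal to it. Let
$U_\pm\subset\HH^d\cup\partial\HH^d$ be small neighborhoods of its endpoints.
Any isometry $h$ with $h^{\pm1}o\in U_\pm$ is loxodromic, with axis close to
this geodesic. So its axis crosses $\Pi$ obliquely within distance $1$ of $o$.

As $a$ ranges over large balls in a lattice, the pairs $(ao,a^{-1}o)$
equidistribute with respect to the product of the visual measures
\cite[Th\'eor\`eme~4.1.1]{Roblin}. Hence $\gg e^{(d-1)L/2}$ elements
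$a\in\Gamma_0$ satisfy
$$
d(o,ao)\le L/2,\qquad ao\in U_+,\qquad a^{-1}o\in rU_- .
$$
For each of them, let $A$ be the axis of $h=ar$. The element $h^2\in\Gamma_0$
translates $A$ by at most $L$. The geodesic $a^{-1}A=rh^{-1}A=rA$ differs from
$A$ and meets it on $\Pi$. Thus $A$ covers a nonsimple closed geodesic of length
at most $L$.

Such a closed geodesic has $O(L)$ lifts passing within distance $1$ of $o$. Each
lift is preserved by $O(L)$ elements of the discrete group
$\langle\Gamma_0,r\rangle$ that move $o$ by at most $L/2$. So it arises from
$O(L^2)$ elements $a$, which proves the bound. A lattice of type~I is
commensurable with the integral isometry group of a quadratic form over a
number field, and the reflection in any spacelike vector over that field
commensurates it.
\end{proof}

\paragraph{\textbf{Further directions.}}
These results suggest that $h^\ns(M)\le(d-1)/2$ for every finite-volume
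hyperbolic $d$-manifold with $d\ge3$. We have proved this only for orientable
arithmetic $3$-manifolds. By Theorem~\ref{thm:other}(ii), it would be sharp in
every dimension. By Theorem~\ref{thm:other}(i), a closed orientable
counterexample in dimension three would need exponentially many distinct
crossing angles. We do not expect the exponent $11/12$ to be optimal.

\end{document}
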